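\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\def\RR{{\mathbb R}} \def\TT{{\mathbb T}} \def\ZZ{{\mathbb Z}}
\def\cF{{\mathcal F}} \def\cG{{\mathcal G}}
\def\Si{\Sigma} \def\La{\Lambda}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{ques}[theo]{Question}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\title{Anosov flows transverse to a closed hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed hypersurface transverse to a codimension one Anosov flow, in dimension at least four, is a global cross section. So Verjovsky's conjecture, which is false in general, holds for every flow that can be cut along a transverse hypersurface. We also prove the following:
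\begin{enumerate}
\item a codimension one Anosov flow in dimension at least four either is a suspension or has a periodic orbit in every homology class;
\item no diffeomorphism glues the higher-dimensional attractors and repellers of Franks and Williams into an Anosov flow, which answers a question of Barthelm\'e, Bonatti, Gogolev and Rodriguez Hertz;
\item the five-dimensional Franks--Williams plugs are contained in no Anosov flow on a closed five-manifold.
\end{enumerate}
\end{abstract}

\section{Introduction}

\subsection{Context and main result}

A smooth vector field $X$ on a closed connected $n$-manifold $M$ is \emph{Anosov} if its flow preserves a splitting $TM=E^s\oplus\RR X\oplus E^u$, contracting $E^s$ and expanding $E^u$ uniformly. It has \emph{codimension one} if $E^s$ or $E^u$ is a line bundle. We call \emph{closed transversal} a closed connected embedded hypersurface which is transverse to $X$. A closed transversal meeting every half-orbit is a \emph{global cross section}, and $X$ is a \emph{suspension} if it has one.

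Verjovsky's conjecture \cite{Ve} asserted that every codimension one Anosov flow in dimension $n\geq 4$ is a suspension. It was proved under additional hypotheses:
\begin{itemize}
\item by Plante, when $E^s\oplus E^u$ is integrable \cite{Pl1}, and when $\pi_1(M)$ is solvable (\cite{Pl2}, see also \cite{Mat});
\item by Ghys \cite{Gh} and Simi\'c \cite{Si}, when the invariant bundles are regular enough.
\end{itemize}
Fenley, Mann and Potrie \cite{FMP} have recently disproved it, with examples on circle bundles over hyperbolic three-manifolds.

These examples raise the question of which three-dimensional constructions survive in higher dimension. Many of those constructions glue pieces along closed transversals. Franks and Williams \cite{FW} obtained a non-transitive Anosov flow in this way. Bonatti and Langevin \cite{BL} obtained a transitive one, having a closed transversal which misses an orbit, and B\'eguin, Bonatti and Yu \cite{BBY} proved a general gluing theorem. Verjovsky showed that the first example has no codimension one analogue in higher dimension. To our knowledge, the question was open for the transitive examples. We answer it, with no hypothesis on $\pi_1(M)$ or on the regularity of the bundles.

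\begin{theo}\label{t.main}
Let $X$ be a codimension one Anosov vector field on a closed connected manifold of dimension $n\geq4$. Then every closed transversal $\Si$ of $X$ is a global cross section.
\end{theo}

By the theorem of Franks and Newhouse \cite{Fr,Ne}, $\Si$ is then homeomorphic to $\TT^{n-1}$, and the return map is topologically conjugate to a linear automorphism.

\subsection{Consequences for gluing constructions}

We use the vocabulary of \cite{BBY}, in any dimension. A \emph{hyperbolic plug} is a compact manifold $V$ with a non-singular vector field transverse to $\partial V$, whose maximal invariant set is hyperbolic. Suppose that $V$ is a submanifold of codimension zero of $M$, or that $M$ is obtained by gluing boundary components of $V$. Then each component of $\partial V$ gives a closed transversal which misses the maximal invariant set. Hence:

\begin{coro}\label{c.plug}
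Consider a hyperbolic plug of dimension $n\geq4$, whose boundary and maximal invariant set are non-empty, and whose stable or unstable bundle has rank one. It cannot be embedded in an Anosov flow on a closed connected $n$-manifold, and no gluing of its exit boundary to its entrance boundary produces such a flow.
\end{coro}

Paulet \cite{Pa} has extended the three-dimensional gluing theorem to boundaries containing finitely many periodic orbits. This more general type of hypersurface is excluded as well.

\begin{coro}\label{c.quasi}
Let $X$ be as in Theorem~\ref{t.main}. Let $\Si$ be a closed connected embedded hypersurface, transverse to $X$ outside a finite family of periodic orbits contained in $\Si$. Then this family is empty, and $\Si$ is a global cross section.
\end{coro}

\subsection{Homology classes of periodic orbits}

The criterion of Schwartzman and Fried \cite{Sc,Fri1} produces a global cross section from a cohomology class which is positive on all homology directions. In our setting a weak inequality is enough. This fails in dimension three, as the class dual to the torus of \cite{BL} shows.

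\begin{theo}\label{t.full}
Let $X$ be as in Theorem~\ref{t.main}. If some non-zero class in $H^1(M;\RR)$ is non-negative on every periodic orbit, then $X$ is a suspension. Otherwise, every element of $H_1(M;\ZZ)$ is represented by a periodic orbit.
\end{theo}

\subsection{The Franks--Williams plugs}

Our last two results concern bundles of rank at least two. Let $f$ be a derived from Anosov (DA) diffeomorphism of $\TT^2$ with a source $p$, and let $B$ be a hyperbolic automorphism of $\TT^d$, $d\geq2$. Take the suspension of $B\times f$ and remove a tubular neighbourhood of the orbit of $\TT^d\times\{p\}$. This gives an attracting hyperbolic plug $V_B$, whose boundary is described in Section~\ref{s.FW}.

Franks and Williams \cite{FW} proposed to build non-transitive Anosov flows by gluing $V_B$ to a plug $V_C$ with reversed time. Barthelm\'e, Bonatti, Gogolev and Rodriguez Hertz \cite[\S2.2]{BBGR} showed that the fibrewise affine gluing maps do not have the required transversality. They asked whether the construction can be repaired with more general diffeomorphisms. It cannot.

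\begin{theo}\label{t.FW}
Let $B$ and $C$ be hyperbolic automorphisms of $\TT^d$. For every diffeomorphism $H\colon\partial V_B\to\partial V_C$, the flow obtained by gluing $V_B$ to the time reversal of $V_C$ along $H$ fails to be Anosov.
\end{theo}

In dimension three, an orientable attracting hyperbolic plug always embeds in an Anosov flow, up to topological equivalence \cite{BBY}. One could therefore hope to complete $V_B$ with other plugs. The next statement applies in particular whenever $d=2$.

\begin{theo}\label{t.noembed}
If the stable space of $B$ has odd dimension, then $V_B$ cannot be smoothly embedded in an Anosov flow on a closed manifold of the same dimension.
\end{theo}

\subsection{What remains open}

Theorem~\ref{t.main} does not decide Verjovsky's conjecture in dimension $n\geq5$: it shows that a counterexample has no closed transversal. We also leave open the following two questions.

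\begin{ques}
Is a codimension one Anosov flow in dimension $n\geq 4$ a suspension as soon as $\pi_1(M)$ contains $\ZZ^{n-1}$?
\end{ques}

\begin{ques}
Does Theorem~\ref{t.noembed} hold without the parity assumption?
\end{ques}

\part{Proof of Theorem~\ref{t.main}}

The weak unstable foliation induces a foliation by curves on a closed transversal. We shall establish an alternative. If one of these curves crosses all the orbits of its weak unstable leaf, then the transversal is a global cross section. If none does, then the transversal is a union of two open sets whose components can be pushed into weak stable leaves. For $n\geq4$, the second case contradicts transitivity.

\section{Notation and classical facts}

We denote by $X^t$ the flow of $X$, by $W^s,W^u$ its weak foliations, and by $W^{ss}$ its strong stable foliation. A subscript $\eta$ indicates a local leaf of size $\eta$. Besides local product structure and shadowing, we use the following facts.

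\begin{enumerate}
\item[(F1)] The fundamental group of a weak leaf of an Anosov flow is trivial, or is generated by a periodic orbit \cite{FH}.
\item[(F2)] If $\La$ is a compact locally maximal hyperbolic set containing the $\alpha$-limit set of a point $x$, then $x\in W^u(z)$ for some $z\in\La$ (the in-phase theorem, see \cite{FH}).
\item[(F3)] A codimension one Anosov flow in dimension $n\geq4$ is transitive \cite{Ve,Mat}. Hence its periodic orbits are dense, and so is each weak leaf \cite{Pl1}.
\item[(F4)] A closed $n$-manifold carrying a codimension one Anosov flow is covered by $\RR^n$ \cite{Ve,Mat}. Hence all its covers are aspherical and its fundamental group has no torsion.
\end{enumerate}

Throughout Part~I, $X$ is as in Theorem~\ref{t.main} and $\Si$ is a closed transversal. Reversing time, we assume $\dim E^u=1$. It is enough to prove the theorem for a component of the preimage of $\Si$ in a finite cover, so we also assume that $E^u$ is oriented. We denote by $h^u$, $u\in\RR$, the continuous flow which moves points at unit speed along the strong unstable leaves.

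We fix $\varepsilon>0$ such that $(y,r)\mapsto X^r(y)$ embeds $\Si\times[-\varepsilon,\varepsilon]$ in $M$. We then fix $\delta>0$ such that the image of $\Si\times[-\varepsilon/2,\varepsilon/2]$ contains every point at distance at most $\delta$ from $\Si$.

\section{The trace of the transversal in an unstable leaf}

\subsection{Traces and their ends}

For $x\in M$, consider the surjective map
$$\Psi_x\colon\RR^2\to W^u(x),\qquad \Psi_x(u,t)=X^t(h^u(x)).$$
It sends vertical lines onto orbits. If $y=\Psi_x(u_0,t_0)$, then
\begin{equation}\label{e.change}
\Psi_y(u,t)=\Psi_x(\kappa(u),t+t_0)
\end{equation}
for an increasing homeomorphism $\kappa$ of $\RR$ with $\kappa(0)=u_0$.

By transversality, the set $T_x=\Psi_x^{-1}(\Si)$ is locally the graph of a continuous function of $u$. Each connected component of $T_x$ is a one-manifold on which $u$ is a local homeomorphism, so it is a graph over an open interval.

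\begin{defi}
For $x\in\Si$, the \emph{trace} of $x$ is the component of $T_x$ containing $(0,0)$. It is the graph of a function $\tau_x$ on an interval $I_x=(a(x),b(x))$. We set
$$P^+=\{x\in\Si:\ b(x)<+\infty\},\qquad P^-=\{x\in\Si:\ a(x)>-\infty\}.$$
The points of $Z=\Si\setminus(P^+\cup P^-)$ are called \emph{complete}.
\end{defi}

\begin{rema}\label{r.box}
By the choice of $\varepsilon$ and $\delta$, the interval $I_x$ contains $[-\delta,\delta]$, and every point of $T_x$ in the box $[-\delta,\delta]\times[-\varepsilon,\varepsilon]$ lies on the trace of $x$.
\end{rema}

\begin{rema}\label{r.complete}
Let $x\in M$ and $(u,t)\in T_x$. By \eqref{e.change}, the point $\Psi_x(u,t)$ is complete if and only if the component of $T_x$ through $(u,t)$ is a graph over the whole line.
\end{rema}

\begin{lemm}\label{l.end}
If $x\in P^+$, then $\tau_x(u)\to+\infty$ as $u\to b(x)$. The same holds at $a(x)$ if $x\in P^-$.
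\end{lemm}

\begin{proof}
Let $u\in I_x$ and $y=\Psi_x(u,\tau_x(u))$. The map $X^{\tau_x(u)}$ sends the strong unstable segment $h^{[u,b(x)]}(x)$ onto $h^{[0,b(y)]}(y)$. The first segment has length $b(x)-u$, which tends to $0$. The second has length at least $\delta$. For every $T$, the norm of $DX^t|_{E^u}$ is bounded uniformly in $t\leq T$. Hence $\tau_x(u)>T$ when $u$ is close to $b(x)$.
\end{proof}

\subsection{Points which are not complete}

For $x\in P^+$, let $e(x)=h^{b(x)}(x)$. The orbit of this point is the first one that the trace of $x$ fails to cross. We show that its weak stable leaf depends on $x$ in a locally constant way. In dimension three, such leaves are the boundary leaves used in \cite{BBY} to describe the laminations on the boundary of a plug.

\begin{lemm}\label{l.open}
Let $x\in P^+$ and $\eta>0$. Every $x'\in\Si$ close enough to $x$ satisfies
$$x'\in P^+,\qquad |b(x')-b(x)|\leq\eta,\qquad e(x')\in X^{[-\eta,\eta]}\big(W^{ss}_\eta(e(x))\big).$$
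\end{lemm}

\begin{proof}
Write $b=b(x)$. By Lemma~\ref{l.end}, $\tau_x$ has a lower bound $m$ on $[0,b)$. There is a constant $C$ such that $\|DX^t|_{E^s}\|\leq C$ for all $t\geq m$. We may decrease $\eta$ so that $C\eta\leq\delta$ and $\eta<\min(\delta,\varepsilon/2)$.

If $x'$ is close to $x$, then $h^u(x')$ is close to $h^u(x)$, uniformly in $u\in[0,b]$. The local product structure gives continuous functions $\sigma,r\colon[0,b]\to\RR$ such that
$$|\sigma(u)-u|\leq\eta,\qquad |r(u)|\leq\eta,\qquad \Psi_{x'}(\sigma(u),r(u))\in W^{ss}_\eta(h^u(x)).$$
For $u<b$, apply $X^{\tau_x(u)}$ to the last relation. We find that $\Psi_{x'}(\sigma(u),\tau_x(u)+r(u))$ is at distance at most $C\eta\leq\delta$ from $\Si$. So there is a continuous function $r'\colon[0,b)\to[-\varepsilon/2,\varepsilon/2]$ such that the path
$$u\longmapsto\big(\sigma(u),\ \tau_x(u)+r(u)+r'(u)\big),\qquad 0\leq u<b,$$
lies in $T_{x'}$.

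This path starts in the box of Remark~\ref{r.box}, so it is contained in the trace of $x'$. As $u\to b$, its first coordinate tends to $\sigma(b)>0$ and its second coordinate tends to $+\infty$. Therefore $b(x')=\sigma(b)$, and the three assertions follow.
\end{proof}

\begin{prop}\label{p.cyclic}
The sets $P^+$ and $P^-$ are open in $\Si$. If $P$ is a connected component of one of them, then the image of $\pi_1(P)$ in $\pi_1(M)$ is cyclic.
\end{prop}

\begin{proof}
By Lemma~\ref{l.open}, $P^+$ is open and $b$ is continuous on it. The same lemma shows that $e$ maps a component $P$ of $P^+$ into a single weak stable leaf, continuously for the topology of that leaf. The maps $x\mapsto h^{\theta b(x)}(x)$, $0\leq\theta\leq1$, form a homotopy from the inclusion of $P$ to $e$. We conclude by (F1). For $P^-$, reverse the orientation of $E^u$.
\end{proof}

\subsection{Complete points}

The next proposition corresponds to a known fact in dimension three: a transverse torus on which the induced foliation has no closed leaf is a global cross section (compare \cite{Ba,Fe}).

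\begin{prop}\label{p.complete}
If $Z\neq\emptyset$, then $\Si$ is a global cross section.
\end{prop}

We first look at the past of a complete point.

\begin{lemm}\label{l.past}
Let $x\in Z$. There is $t<0$ such that $X^t(x)\in\Si$, and for every such $t$ the point $X^t(x)$ is complete.
\end{lemm}

\begin{proof}
Let $\La$ be the union of the orbits which miss $\Si$. This set is compact by transversality. It is locally maximal, being the maximal invariant set of the open set $M\setminus\Si$.

Suppose that $X^t(x)\notin\Si$ for all $t<0$. By transversality again, the $\alpha$-limit set of $x$ misses $\Si$, so it lies in $\La$. By (F2), some point $\Psi_x(u,t)$ belongs to $\La$. But $\tau_x$ is defined at $u$, so the orbit of this point meets $\Si$. This contradiction proves the first assertion.

Now let $t<0$ be such that $(0,t)\in T_x$. The component of $T_x$ through $(0,t)$ is disjoint from the trace of $x$, so it lies below the graph of $\tau_x\colon\RR\to\RR$. It therefore cannot tend to $+\infty$ at a finite value of $u$. By Lemma~\ref{l.end} and \eqref{e.change}, it is a graph over the whole line.
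\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.complete}]
The set $Z$ is compact, by Proposition~\ref{p.cyclic}. Lemma~\ref{l.past} and transversality then give $T>0$ such that the negative orbit of each point of $Z$ returns to $Z$ within time $T$. So the compact set $K=X^{[-T,0]}(Z)$ is invariant in negative time, and
$$K_\infty=\bigcap_{t\geq0}X^{-t}(K)$$
is a non-empty compact invariant set. A point belongs to $K_\infty$ if and only if its orbit meets $Z$ at arbitrarily large times.

Let $y\in K_\infty$, and choose times $t_1<t_2<\cdots$ with $X^{t_j}(y)\in Z$. By Remark~\ref{r.complete}, the components of $T_y$ through the points $(0,t_j)$ are the graphs of functions $\tau_1<\tau_2<\cdots$ defined on $\RR$, and $\Psi_y$ maps these graphs into $Z$. Two visits of an orbit to $\Si$ are separated by a time at least $\varepsilon$. Thus $\tau_j(u)\to+\infty$ for each $u$, which means that $h^u(y)\in K_\infty$.

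Hence $K_\infty$ contains a weak unstable leaf, and $K_\infty=M$ by (F3). So $K=M$: every orbit segment of duration $T$ meets $\Si$.
\end{proof}

\section{The homology class of the transversal}

Let $G$ be the image of $\pi_1(\Si)$ in $\pi_1(M)$, and let $N\to M$ be the covering with fundamental group $G$. The inclusion of $\Si$ lifts to an embedding in $N$. We identify $\Si$ with its image, and denote by $[\Si]$ its class in $H_{n-1}(N;\ZZ/2)$.

\begin{lemm}\label{l.nonzero}
The class $[\Si]$ is not zero.
\end{lemm}

\begin{proof}
Otherwise $\Si$ is the boundary of a compact domain $D\subset N$. Since $\Si$ is connected, the lifted vector field points into $D$ everywhere along $\Si$, or out of $D$ everywhere.

By (F3), some periodic orbit of $X$ meets $\Si$. Let $\gamma$ be a component of its preimage in $N$ which meets $\partial D$. Then $\gamma$ is a circle or a properly embedded line. It is not a circle, because it crosses $\partial D$ only once. It is not a properly embedded line, because one of its halves stays in $D$.
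\end{proof}

\begin{lemm}\label{l.zero}
If $Z=\emptyset$, then the embedding $\Si\to N$ factors up to homotopy through a two-dimensional complex.
\end{lemm}

\begin{proof}
The open sets $P^+$ and $P^-$ cover $\Si$. Choose a smooth function $\chi\colon\Si\to[0,1]$ equal to $0$ outside $P^+$ and to $1$ outside $P^-$, and a regular value $c\in(0,1)$. The hypersurface $\chi^{-1}(c)$ cuts $\Si$ into finitely many compact connected pieces, each contained in $P^+$ or in $P^-$.

By van Kampen's theorem, $\pi_1(\Si)$ is the fundamental group of a finite graph of groups, whose edge maps need not be injective. The vertex groups are the fundamental groups of the pieces, and the edge groups are those of the components of $\chi^{-1}(c)$.

Divide each of these groups by the kernel of its map to $\pi_1(M)$. The edge maps become injective. By Proposition~\ref{p.cyclic} and (F4), every group becomes trivial or infinite cyclic. Let $G'$ be the fundamental group of this new graph of groups. By construction, the homomorphism $\pi_1(\Si)\to G$ factors through $G'$.

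Realize the new graph of groups by a graph of spaces $Q$ whose vertex and edge spaces are points or circles. Then $Q$ has dimension at most two. It is aspherical, because the edge maps are injective on fundamental groups \cite{SW}. The manifold $N$ is aspherical by (F4). So the homomorphisms $\pi_1(\Si)\to G'\to G$ are induced by maps $\Si\to Q\to N$, whose composition is homotopic to the given embedding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Since $n-1\geq3$, a two-dimensional complex has no homology in degree $n-1$. Lemmas~\ref{l.nonzero} and~\ref{l.zero} therefore imply that $Z\neq\emptyset$, and Proposition~\ref{p.complete} applies.
\end{proof}

\begin{rema}
For transitive flows in dimension three, everything above holds except the last step. For the torus of \cite{BL}, the components of $P^\pm$ are annuli and the complex $Q$ can be taken to be a torus.
\end{rema}

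\part{Applications and further obstructions}

\section{Non-negative cohomology classes}

\subsection{From a class to a closed transversal}

The next lemma is a known consequence of Conley's theory; see Mosher \cite{Mo} and Marty \cite{Mar} for more precise statements. We include a proof of the version we need.

\begin{lemm}\label{l.conley}
Let $X$ be an Anosov vector field on $M$, and let $\alpha\in H^1(M;\ZZ)$ be a primitive class which is non-negative on every periodic orbit. Then the lift of $X$ to some finite cyclic cover of $M$ has a closed transversal.
\end{lemm}

\begin{proof}
Let $\widehat M$ be the infinite cyclic cover defined by $\alpha$, with deck generator $S$. Choose a smooth function $\ell\colon\widehat M\to\RR$ such that $\ell\circ S=\ell+1$. A \emph{$\rho$-chain} is a finite sequence $(x_i)$ such that $d(X^{t_i}(x_i),x_{i+1})<\rho$ for some times $t_i\geq1$.

Fix $\rho>0$ small enough for the following two properties. First, $\ell$ varies by less than $1$ between points at distance at most $\rho$. Second, each closed $2\rho$-chain in $M$, completed by short geodesics, is freely homotopic to a positive multiple of a periodic orbit. The second property comes from the shadowing theorem.

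Let $U\subset\widehat M$ be the union of $\{\ell>0\}$ and of all $\rho$-chains starting in this set. It is open, and it contains the $\rho$-neighbourhood of $F=\bigcup_{t\geq1}X^t(U)$.

We claim that $\ell$ is bounded below on $U$. Subdividing a chain, we may assume that all $t_i\leq2$, so that $\ell$ changes by a bounded amount at each step. A chain going very far down thus has a long subsequence along which $\ell$ decreases by at least $1$ at each step. Two terms of this subsequence project to points of $M$ at distance less than $\rho$. The part of the chain between them gives a closed $2\rho$-chain in $M$ on which $\alpha$ is negative. This is impossible, and the claim is proved.

Choose a smooth function $\chi\colon\widehat M\to[0,1]$ equal to $1$ on $F$ and to $0$ outside $U$, and put
$$k=\int_0^3\chi\circ X^t\,dt.$$
Then $k=0$ where $\ell$ is very negative, and $k=3$ where $\ell$ is large. So the level $k^{-1}(3/2)$ is compact and non-empty.

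Let $x$ be a point of this level. We have $x\notin U$, since otherwise $k(x)\geq2$. We also have $X^t(x)\in U$ for some $t\in[0,2]$, since otherwise $k(x)\leq1$. Hence
$$dk(X)(x)=\chi(X^3(x))-\chi(x)=1.$$
So a component of $k^{-1}(3/2)$ is a closed transversal in $\widehat M$. Being compact, it embeds in $\widehat M/\langle S^j\rangle$ for $j$ large.
\end{proof}

\subsection{Proofs of Theorem~\ref{t.full} and Corollary~\ref{c.quasi}}

Let $\mathcal C\subset H_1(M;\RR)$ be the convex cone generated by the periodic orbits of a transitive Anosov flow. We use two results about this cone. By Fried \cite{Fri1}, it is generated by finitely many periodic orbits. By Sharp \cite{Sh}, if it is the whole space, then every element of $H_1(M;\ZZ)$ is represented by a periodic orbit.

\begin{proof}[Proof of Theorem~\ref{t.full}]
If no non-zero class is non-negative on $\mathcal C$, then $\mathcal C=H_1(M;\RR)$ and Sharp's theorem applies.

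Otherwise the dual cone of $\mathcal C$ is a non-zero rational polyhedral cone, so it contains a primitive integral class. By Lemma~\ref{l.conley} and Theorem~\ref{t.main}, the lift of $X$ to a finite cyclic cover is a suspension. This cover thus carries a closed one-form which is positive on the vector field. Averaging over the deck group gives such a form on $M$. After a small perturbation its periods are rational, so it defines a fibration of $M$ over the circle whose fibres are global cross sections.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.quasi}]
The periodic orbits contained in $\Si$ have codimension $n-2\geq2$ in $\Si$. So the coorientation defined by $X$ on their complement extends to $\Si$. A local defining function $k$ of $\Si$, compatible with this coorientation, satisfies $dk(X)\geq-C|k|$ for some constant $C$. By Gronwall's inequality, no orbit passes locally from $\{k\geq0\}$ to $\{k<0\}$.

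If $\Si$ separated $M$, an orbit crossing it transversely could never come back, contradicting the density of periodic orbits. So the class $\alpha$ dual to $\Si$ is not zero. In the associated cyclic cover, the closed positive side of each lift of $\Si$ is invariant in positive time. Hence $\alpha$ is non-negative on periodic orbits, and $X$ is a suspension by Theorem~\ref{t.full}.

By \cite{Fr,Ne}, $M$ is homeomorphic to the mapping torus of a hyperbolic toral automorphism, so $H^1(M;\RR)$ is spanned by the class dual to a global cross section. Therefore $\alpha$ vanishes on no periodic orbit. Since $\alpha$ vanishes on every loop in $\Si$, this hypersurface contains no periodic orbit, and Theorem~\ref{t.main} applies to it.
\end{proof}

\section{The boundary of a Franks--Williams plug}\label{s.FW}

This section does not use Part~I.

\subsection{The entrance foliation}

The DA diffeomorphism $f$ preserves the linear stable foliation of the automorphism from which it is derived. We take it to be linear near its source: in suitable coordinates $f(a,b)=(\mu a,\lambda b)$ with $\mu,\lambda>1$, and the preserved foliation is given by $db=0$. Write $\RR^d=E^s_B\oplus E^u_B$ and $v=v_s+v_u$. Put
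$$\widehat\Si_B=\RR^d\times(\RR^2\setminus\{0\}),\qquad g(v,a,b)=(Bv,\mu a,\lambda b).$$
Let $G_B=\ZZ^d\rtimes\ZZ$ be the group generated by $g$ and by the integer translations in $v$.

Each orbit coming out of the removed repeller crosses $\partial V_B$ exactly once. This identifies $\partial V_B$ with $\widehat\Si_B/G_B$. The weak stable foliation of the attractor induces on $\partial V_B$ the \emph{entrance foliation} $\cF_B$, whose lift to $\widehat\Si_B$ is defined by
$$dv_u=0,\qquad db=0.$$

If $V_B$ is embedded in an Anosov flow, then the weak unstable foliation of that flow induces a foliation $\cG$ on $\partial V_B$. Its tangent bundle is continuous and is a complement of $T\cF_B$.

\subsection{Gluing two plugs: proof of Theorem~\ref{t.FW}}

Consider $P=\{b=0,\ a>0\}\subset\widehat\Si_B$, with the coordinate $t=\log a/\log\mu$. The group $G_B$ acts cocompactly on $P$, and $g(v,t)=(Bv,t+1)$. We fix an invariant Riemannian metric. The lifted leaves of $\cF_B$ in $P$ are the sets $(v+E^s_B)\times\RR$. They are complete and have dimension $k=\dim E^s_B+1\geq2$. They have exponential volume growth, since a vector $w\in E^s_B$ at an integer level $t=j$ has norm comparable to $|B^{-j}w|$.

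The proof of the following lemma is a path lifting argument of the kind used for radiant affine structures; compare \cite{Fri2}.

\begin{lemm}\label{l.radiant}
Let $A$ be a linear automorphism of $\RR^k$ whose eigenvalues have modulus greater than $1$. There is no $\ZZ^d$-invariant $C^1$ map $\Phi\colon P\to\RR^k$ which satisfies $\Phi\circ g=A\Phi$ and is a local diffeomorphism on each leaf.
\end{lemm}

\begin{proof}
Suppose that $\Phi$ exists, and let $d_L\Phi$ be its differential along the leaves. By equivariance and cocompactness, there is a constant $c$ such that, for every $j\in\ZZ$,
\begin{equation}\label{e.scale}
|\Phi|\leq c\,\|A^j\|\quad\text{and}\quad\|(d_L\Phi)^{-1}\|\leq c\,\|A^{-j}\|\qquad\text{on }\{j\leq t\leq j+1\}.
\end{equation}
In particular $\Phi\to0$ uniformly as $t\to-\infty$.

Fix a leaf $L$, and consider a partial lift to $L$ of a compact $C^1$ path in $\RR^k\setminus\{0\}$. Along this lift $|\Phi|$ is bounded below, hence so is $t$. By \eqref{e.scale} the lift has finite length, so it can be continued. Therefore
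$$\Phi\colon L\setminus\Phi^{-1}(0)\to\RR^k\setminus\{0\}$$
is a covering. Its total space is connected, since the zeros of $\Phi|_L$ are isolated and $k\geq2$.

Suppose that $\Phi$ has a zero in $L$. Then the covering has a section over a small punctured ball, which is a deformation retract of the base, so it has a single sheet. It follows that $\Phi\colon L\to\RR^k$ is a homeomorphism. This is impossible, since $\Phi\to0$ as $t\to-\infty$.

So $\Phi$ has no zero on $P$, and it induces a map between the compact manifolds $P/G_B$ and $Y=(\RR^k\setminus\{0\})/A$. Its restriction to a leaf $L$ is a covering of $Y$, whose differential is bounded and has bounded inverse. The group $\pi_1(Y)$ is virtually abelian. Hence $L$ has polynomial volume growth, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.FW}]
Suppose that the glued flow is Anosov. Then $\cG=H^*\cF_C$ is complementary to $\cF_B$. We denote by $g',\lambda'$ the analogues of $g,\lambda$ for $V_C$.

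We have $\pi_1(\partial V_B)=G_B\times\ZZ$. Since $G_B$ has trivial centre, $\widehat\Si_B$ is the cover associated with the centre of this group. So $H$ lifts to a diffeomorphism
$$(v',a',b')\colon\widehat\Si_B\to\widehat\Si_C,$$
equivariant under an isomorphism $G_B\to G_C$. The subgroup $\ZZ^d$ is the common kernel of all homomorphisms to $\ZZ$. Hence this isomorphism restricts to a matrix $D\in GL(d,\ZZ)$, and it sends $g$ to $g'^{\,\pm1}$ followed by an integer translation $w$.

\emph{First case: the exponent is $-1$.} The functions $b$ and $b'$ are $\ZZ^d$-invariant, and $b\circ g=\lambda b$, $b'\circ g=b'/\lambda'$. So the function
$$|b|^{\log\lambda'}\,|b'|^{\log\lambda}$$
descends to $\partial V_B$, where it has a positive maximum. At a maximum point, the non-zero forms $db$ and $db'$ are proportional. The first vanishes on $T\cF_B$ and the second on $T\cG$. These two spaces thus lie in a common hyperplane, a contradiction.

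\emph{Second case: the exponent is $+1$.} Then $DB=CD$, and so $D(E^s_B)=E^s_C$. Let $\pi$ be the projection onto $E^u_C$ along $E^s_C$. The map $\phi=\pi(v'-Dv)$ is $\ZZ^d$-invariant and satisfies $\phi\circ g=C\phi+\pi(w)$. As $C-I$ is invertible, we can add a constant to $\phi$ to obtain $\phi\circ g=C\phi$.

The map $\pi(Dv)$ is constant on each lifted leaf of $\cF_B$. Along such a leaf, $\Phi=(\phi,b')$ therefore has the same differential as $(\pi(v'),b')$. The latter map is the submersion which defines the lift of $\cG$. Since $\cG$ is complementary to $\cF_B$, the map $\Phi$ is a local diffeomorphism on each leaf. This contradicts Lemma~\ref{l.radiant}, with $A=C|_{E^u_C}\oplus\lambda'$.
\end{proof}

\subsection{Embedding one plug: proof of Theorem~\ref{t.noembed}}

Suppose that $V_B$ is embedded in an Anosov flow, and lift $\cG$ to $\widehat\Si_B$. The map $(v_u,b)$ is a local diffeomorphism on each leaf of $\cG$. So each leaf is foliated by curves on which $v_u$ is constant, and these curves are parametrized by $b$. Their velocity is a continuous $\ZZ^d$-invariant vector field
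$$\xi=\frac{\partial}{\partial b}+\alpha\frac{\partial}{\partial a}+\beta,\qquad \alpha\in\RR,\quad\beta\in E^s_B.$$
Let $F=\{v_u=0,\ b=1\}$, identified with $E^s_B\times\RR$. Starting from $x\in F$, follow the curve through $x$ until $b=\lambda$, and then apply $g^{-1}$. Denote the resulting point by $\psi(x)$.

\begin{lemm}\label{l.return}
The map $\psi$ is a well-defined homeomorphism of $F$, and $\psi(x)=Rx+o(|x|)$ as $|x|\to\infty$, where $R(v_s,a)=(B^{-1}v_s,a/\mu)$.
\end{lemm}

\begin{proof}
Since $\cG$ is $g$-invariant, we have $g_*\xi=\lambda\xi$. In other words,
$$\alpha\circ g=\frac{\mu}{\lambda}\,\alpha,\qquad \beta\circ g=\frac1\lambda\,B\beta.$$
Write a point of the slab $\{1\leq b\leq\lambda\}$ as $g^j(y)$, with $y$ in a fixed set which is compact modulo $\ZZ^d$. The integer $j$ is bounded below. It tends to $+\infty$ exactly when $|a|$ does, and then $|a|$ is comparable to $\mu^j$.

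Hence, on the slab, $\beta$ is bounded, $|\alpha|\leq c(1+|a|)$ for some constant $c$, and $\alpha=o(|a|)$ as $|a|\to\infty$, uniformly in $v$. So the curves cross the whole slab in both directions. During the crossing, $v_s$ changes by a bounded amount and $a$ changes by $O(1)+o(|a|)$. Finally $\psi$ and its inverse are continuous, because they are holonomy maps of $\cG$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.noembed}]
The homeomorphism $\psi^2$ preserves orientation and is equal to $R^2x+o(|x|)$ at infinity. Since $I-R^2$ is invertible, the fixed point set of $\psi^2$ is compact. Its total index is
\begin{equation}\label{e.index}
\operatorname{sign}\det(I-R^2)=(-1)^{\dim E^s_B}=-1.
\end{equation}

A fixed point of $\psi^2$ gives a loop in $\partial V_B$ contained in a leaf of $\cG$. The germ of $\psi^2$ at this point is the holonomy of the weak unstable foliation along that loop. By (F1), this germ is either the identity, or is topologically conjugate to a non-zero power of the return map of a periodic orbit on its local strong stable manifold. In the second case, the fixed point is isolated and is a sink or a source.

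The fixed points of the first kind form an open set. This set is also closed, because the other fixed points are isolated. Being compact, it is not all of $F$, so it is empty.

Thus every fixed point is a sink or a source. A sink has index $1$. An orientation preserving source has index $(-1)^{\dim F}$, which is also $1$ since $\dim F=\dim E^s_B+1$ is even. The total index is therefore non-negative, and this contradicts \eqref{e.index}.
\end{proof}

\begin{thebibliography}{BBGR}

\bibitem[Ba]{Ba} T. Barbot, \emph{Mise en position optimale de tores par rapport \`a un flot d'Anosov}, Comment. Math. Helv. 70 (1995).

\bibitem[BBGR]{BBGR} T. Barthelm\'e, C. Bonatti, A. Gogolev and F. Rodriguez Hertz, \emph{Anomalous Anosov flows revisited}, Proc. London Math. Soc. 122 (2021); arXiv:1712.07755.

\bibitem[BBY]{BBY} F. B\'eguin, C. Bonatti and B. Yu, \emph{Building Anosov flows on $3$-manifolds}, Geom. Topol. 21 (2017).

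\bibitem[BL]{BL} C. Bonatti and R. Langevin, \emph{Un exemple de flot d'Anosov transitif transverse \`a un tore et non conjugu\'e \`a une suspension}, Ergodic Theory Dynam. Systems 14 (1994).

\bibitem[Fe]{Fe} S. Fenley, \emph{One sided branching in Anosov foliations}, Comment. Math. Helv. 70 (1995).

\bibitem[FMP]{FMP} S. Fenley, K. Mann and R. Potrie, \emph{Exotic codimension one Anosov flows}, arXiv:2605.25082 (2026).

\bibitem[FH]{FH} T. Fisher and B. Hasselblatt, \emph{Hyperbolic flows}, Zurich Lectures in Advanced Mathematics, EMS, 2019.

\bibitem[Fr]{Fr} J. Franks, \emph{Anosov diffeomorphisms}, in Global Analysis, Proc. Sympos. Pure Math. 14, AMS, 1970.

\bibitem[FW]{FW} J. Franks and R. Williams, \emph{Anomalous Anosov flows}, Lecture Notes in Math. 819, Springer, 1980.

\bibitem[Fri1]{Fri1} D. Fried, \emph{The geometry of cross sections to flows}, Topology 21 (1982).

\bibitem[Fri2]{Fri2} D. Fried, \emph{Closed similarity manifolds}, Comment. Math. Helv. 55 (1980).

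\bibitem[Gh]{Gh} \'E. Ghys, \emph{Codimension one Anosov flows and suspensions}, Lecture Notes in Math. 1331, Springer, 1988.

\bibitem[Mar]{Mar} T. Marty, \emph{Partial section III: for Anosov flows}, arXiv:2605.30956 (2026).

\bibitem[Mat]{Mat} S. Matsumoto, \emph{Codimension one Anosov flows}, Lecture Notes Series 27, Seoul National University, 1995.

\bibitem[Mo]{Mo} L. Mosher, \emph{Equivariant spectral decomposition for flows with a $\ZZ$-action}, Ergodic Theory Dynam. Systems 9 (1989).

\bibitem[Ne]{Ne} S. Newhouse, \emph{On codimension one Anosov diffeomorphisms}, Amer. J. Math. 92 (1970).

\bibitem[Pl1]{Pl1} J. Plante, \emph{Anosov flows}, Amer. J. Math. 94 (1972).

\bibitem[Pl2]{Pl2} J. Plante, \emph{Anosov flows, transversely affine foliations, and a conjecture of Verjovsky}, J. London Math. Soc. 23 (1981).

\bibitem[Sc]{Sc} S. Schwartzman, \emph{Asymptotic cycles}, Ann. of Math. 66 (1957).

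\bibitem[SW]{SW} P. Scott and T. Wall, \emph{Topological methods in group theory}, London Math. Soc. Lecture Note Ser. 36, 1979.

\bibitem[Sh]{Sh} R. Sharp, \emph{Closed orbits in homology classes for Anosov flows}, Ergodic Theory Dynam. Systems 13 (1993).

\bibitem[Si]{Si} S. Simi\'c, \emph{Codimension one Anosov flows and a conjecture of Verjovsky}, Ergodic Theory Dynam. Systems 17 (1997).

\bibitem[Ve]{Ve} A. Verjovsky, \emph{Codimension one Anosov flows}, Bol. Soc. Mat. Mexicana 19 (1974).

\end{thebibliography}

\end{document}
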